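\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Lv}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title[The $\dbar$-Neumann problem of variable order]
{The $\dbar$-Neumann problem in Sobolev topologies of variable order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every smoothly bounded pseudoconvex domain in $\C^n$ we exhibit a Sobolev
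inner product, of variable and arbitrarily small order, whose $\dbar$-Neumann
operator is compact and globally regular. No integer order has this property:
on each worm domain the $W^s$ Neumann operator is irregular for every $s$.
We also prove that every smoothly bounded pseudoconvex domain is a hyperplane
section of one whose classical Neumann operator is compact. Consequently
global regularity imposes no lower bound on the Diederich--Forn\ae ss index,
and it is not determined by the Taylor series of the boundary at the weakly
pseudoconvex points.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega\subset\C^n$ is a bounded pseudoconvex domain with
$C^\infty$ boundary $b\Omega$. For an integer $s\ge0$, the Sobolev space
$W^s(\Omega)$ carries the inner product
\begin{equation}\label{sob}
\la f,g\ra_s=\sum_{|\alpha|\le s}\frac{|\alpha|!}{\alpha!}
\int_\Omega D^\alpha f\,\overline{D^\alpha g}\,dV,
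\end{equation}
where the derivatives are taken in the $2n$ real coordinates. On forms we sum
over the coefficients. We abbreviate $\la\cdot,\cdot\ra_0$ and $\|\cdot\|_0$
to $(\cdot,\cdot)$ and $\|\cdot\|$.

Given such an inner product, we close $\dbar$ starting from the forms that are
smooth on $\overline\Omega$, and we let $\dbar^*$ be the Hilbert space adjoint.
The associated $\dbar$-Neumann problem is
\begin{equation}\label{neu}
\begin{cases}
(\dbar\dbar^*+\dbar^*\dbar)u=f&\text{on }\Omega,\\
u,\ \dbar u\in\dom\dbar^*.
\end{cases}
\end{equation}
Its solution operator is the \emph{Neumann operator}. For the inner product
\eqref{sob} we denote it by $N_s$ and speak of the $(\dbar,s)$-Neumann
problem. If $\dbar f=0$, then $\dbar^*N_sf$ is the solution of $\dbar u=f$ of
least norm, called the \emph{canonical solution}. An operator is
\emph{globally regular} if it preserves smoothness on $\overline\Omega$.

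Kohn \cite{Ko1} proved that $\dbar u=f$ has a solution smooth on
$\overline\Omega$ whenever $f$ is smooth on $\overline\Omega$ and
$\dbar$-closed. He used the weights $e^{-t|z|^2}$, each of which controls a
finite number of derivatives, and the smooth solution is obtained by a limiting
process. The classical operator $N_0$ is globally regular when it is compact
\cite{KN}. On the worm domains of Diederich and Forn\ae ss \cite{DF2} it is not
globally regular; this is Christ's theorem \cite{Ch}, which followed work of
Kiselman \cite{Ki} and Barrett \cite{Ba}. In search of better canonical
solutions, Fontana, Krantz and Peloso \cite{FKP} introduced the
$(\dbar,s)$-Neumann problem, proved that $N_s$ exists, and computed $\dbar^*$.
Regularity results under nondegeneracy hypotheses on the Levi form are in
\cite{Bo} and \cite{FKP2}. Projections and solution operators that are not
canonical are studied in \cite{BEP} and \cite{Eh}.

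The question raised by \cite{FKP} is whether a change of Sobolev topology can
make \eqref{neu} globally regular on all pseudoconvex domains. We show in
Section 2 that the inner products \eqref{sob} never do so, with or without
Kohn's weights. In Section 3 we show that the answer becomes positive once the
order of the Sobolev space is allowed to depend on the point. If the order is
strictly plurisuperharmonic near the boundary, then the Neumann operator is
compact and globally regular in every positive degree, with no further
hypothesis on $\Omega$. The reason is that a norm of order $\sigma(z)$ acts at
frequency $e^t$ as the weight $e^{2t\sigma(z)}$, so that a single inner product
contains Kohn's weights for all large $t$.

In Section 4 we produce the same effect geometrically, and obtain results on
the classical problem. Every $\Omega$ is a hyperplane section of an explicit
smoothly bounded pseudoconvex domain in $\C^{n+1}$ on which $N_0$ is compact.
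This gives a weight on $\Omega$ whose Bergman projection is globally regular.
It also bears on the problem of characterizing global regularity (see
\cite{BS}). Lower bounds for the Diederich--Forn\ae ss index are known to give
Sobolev estimates \cite{Ko2}, \cite{BC}, and index one gives global regularity
when the Levi eigenvalues are comparable \cite{LS}. We find that there is no
converse in dimension three or more. We also find two domains that have the
same weakly pseudoconvex points, and agree to infinite order at all of them,
of which only one has a globally regular Neumann operator.

The closest antecedent of Section 4 is the paper of Wang, Yuan and Zhang
\cite{WYZ}. They construct a Reinhardt domain in $\C^3$ with compact Neumann
operator and an analytic disc in the boundary. The idea that an infinitely flat
transverse direction can supply unbounded curvature is theirs. Section 2 uses
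Kiselman's reduction to one variable, Barrett's dilations, and Christ's plan of
proving an a priori estimate away from exceptional exponents. Sobolev spaces of
variable order go back to \cite{UB}, and they are used to create discrete
spectrum in hyperbolic dynamics \cite{FS}. The use of a different weight in
each dyadic band of frequencies comes from Catlin \cite{Ca}.

\section{Irregularity of the $(\dbar,s)$-Neumann problem}

Fix $\mu>0$ and a smooth, even, convex function $\phi\ge0$ on $\R$ with zero
set $[-\mu,\mu]$. The corresponding worm domain is
$$
\W=\{(z_1,z_2):z_2\ne0,\ |z_1-e^{ix}|^2<1-\phi(x)\},\qquad x=\log|z_2|^2 .
$$
It is smoothly bounded and pseudoconvex \cite{DF2}. We call a function
\emph{invariant} if it is unchanged by the rotations of $z_2$.

\begin{thm}\label{irr}
Let $s\ge0$ be an integer, and let $m\in C^\infty(\overline\W)$ be positive and
invariant. Let $P$ be the projection of $W^s(\W)$ onto its holomorphic
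functions that is orthogonal for \eqref{sob}, with $dV$ replaced by $m\,dV$.
Then there is $v\in C^\infty(\overline\W)$ with
$Pv\notin C^\infty(\overline\W)$.

In particular, on $(0,1)$ forms, $N_s$ is not globally regular for any $s$, and
neither is the $L^2$ Neumann operator with weight $e^{-t|z|^2}$, for any $t$.
\end{thm}

\begin{proof}
The second assertion follows from the first. Indeed,
$v-Pv=\dbar^*N\dbar v$ for the Neumann operator $N$ in question, and $\dbar^*$
sends smooth forms in its domain to smooth functions. For $s\ge1$ this is
\cite[Proposition 3.3 and Corollary 3.4]{FKP}, and for $s=0$ the adjoint is a
differential operator.

We prove the first assertion in five steps, writing $\la\cdot,\cdot\ra$ for the
weighted inner product.

\smallskip
\emph{Step 1. Reduction to one variable.}
On $\W$ write $z_1=re^{i\theta}$ with $|\theta-x|<\pi/2$. Then
$\zeta=y+i\theta$, where $y=\log r$, is a holomorphic branch of $\log z_1$, and
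$\W$ is given by
$$
r^2+\phi(x)<2r\cos(\theta-x).
$$
For fixed $r$ this is a convex set of pairs $(\theta,x)$, symmetric about the
origin. Thus the fibers of $\zeta$ are annuli, and the vertical sections of
$X=\zeta(\W)$ are symmetric intervals of bounded length. As $y\to-\infty$ they
converge to $(-\beta,\beta)$, where $\beta=\mu+\pi/2$. Put
$\Sigma=\{|\theta|<\beta\}$.

Let $\A$ be the space of invariant holomorphic functions in $W^s(\W)$. Its
elements are functions of $\zeta\in X$. With $f^{(j)}=\p^jf/\p z_1^j$, set
$$
f_j=z_1^{\,j+1-s}f^{(j)},\qquad 0\le j\le s.
$$
Then $f_{j+1}=(\p_\zeta+s-1-j)f_j$. Hence $f_s=p(\p_\zeta)f_0$, where
$p(\lambda)=\prod_{j=0}^{s-1}(\lambda+j)$. For $f,g\in\A$,
\begin{equation}\label{ip}
\la f,g\ra=\sum_{j=0}^s2^j\int_Xe^{2(s-j)y}f_j\,\overline{g_j}\,
\omega\,dy\,d\theta ,
\end{equation}
where $\omega(\zeta)=\pi\int m\,e^x\,dx$, the integral being taken over the
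fiber. Let $m_0(x)$ be the value of $m$ at $z_1=0$. Then
\begin{equation}\label{om}
\omega\text{ is bounded},\qquad
\lim_{y\to-\infty}\omega(y+i\theta)=\omega_0(\theta)
:=\pi\int_{\substack{|x|<\mu\\|\theta-x|<\pi/2}}m_0(x)e^x\,dx ,
\end{equation}
locally uniformly on $(-\beta,\beta)$. On this interval $\omega_0$ is
continuous and positive.

Since $\omega_0$ is a convolution, we have
$$
\Phi(\lambda):=\int e^{2i\lambda\theta}\omega_0(\theta)\,d\theta
=\frac{\sin\pi\lambda}{\lambda}\,\Phi_1(\lambda),\qquad
\Phi_1(\lambda)=\pi\int_{-\mu}^{\mu}e^{2i\lambda x}m_0(x)e^x\,dx .
$$
The function $\Phi_1$ is of exponential type, is positive on the imaginary
axis, and tends to $0$ at both ends of the real axis. By Hadamard's theorem it
has infinitely many zeros. As $\Phi_1(-\bar\lambda)=\overline{\Phi_1(\lambda)}$,
infinitely many of them have positive real part. We can therefore fix a
non-integer $a>0$ such that $\cos2a\beta\ne0$, such that $\Phi\ne0$ on the line
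$\re\lambda=a$, and such that, counting multiplicities,
\begin{equation}\label{zeros}
\Phi\text{ has more than }d:=\lfloor a\rfloor+s
\text{ zeros in the strip }0<\re\lambda<a .
\end{equation}

\smallskip
\emph{Step 2. Limits under dilation.}
For an integer $l$ put
$$
\|f\|_{[l]}^2=\sum_{j=0}^s\int_{X\cap\{|y-l|<1\}}|f_j|^2\omega\,dy\,d\theta .
$$
Suppose that $\nu_k\to+\infty$ are integers and that $h^k\in\A$ satisfy
\begin{equation}\label{win}
\|h^k\|_{[l-\nu_k]}\le Ce^{al}\qquad\text{for all }k,l .
\end{equation}
Set $H^k_j(\zeta)=h^k_j(\zeta-\nu_k)$ and
$\omega_k(\zeta)=\omega(\zeta-\nu_k)$. By \eqref{om}, along a subsequence the
$H_j^k$ converge locally uniformly on $\Sigma$ to holomorphic functions $H_j$.
These are $O(e^{ay})$ on every closed substrip.

For $b\in\R$, define $g^{k,b}\in\A$ by
$g_0^{k,b}(\zeta-\nu_k)=e^{-(\zeta-b)^2}$. Put
$$
\gamma(\zeta)=p(\p_\zeta)e^{-\zeta^2},\qquad
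\kappa(y)=\int\gamma(y-2i\theta)\,\omega_0(\theta)\,d\theta .
$$
We claim that
\begin{equation}\label{lim}
\la h^k,g^{k,b}\ra\longrightarrow2^s\int_\R H_s(y)\,\kappa(y-b)\,dy .
\end{equation}
Translate the integrals in \eqref{ip} by $\nu_k$. By \eqref{win} and the
Gaussian decay, the terms with $j<s$ are $O(e^{-2\nu_k})$. In the term $j=s$,
the region $|y|>R$ contributes uniformly little when $R$ is large. So does the
region $|y|\le R$, $|\theta|>\beta-\eta$ when $\eta$ is small, by the Schwarz
inequality, because its area is $O(R\eta)$ for large $k$. The limit is
therefore
$$
2^s\int_\Sigma H_s(y+i\theta)\,\gamma(y-i\theta-b)\,\omega_0(\theta)\,
dy\,d\theta .
$$
Shifting the contour in $y$, for each $\theta$, gives \eqref{lim}. Another
shift of contour gives
\begin{equation}\label{lap}
\int e^{\lambda y}\kappa(y)\,dy=\Phi(\lambda)\tilde\gamma(\lambda),\qquad
\tilde\gamma(\lambda):=\int e^{\lambda y}\gamma(y)\,dy
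=\sqrt\pi\,p(-\lambda)e^{\lambda^2/4}.
\end{equation}

\smallskip
\emph{Step 3. A consequence of regularity.}
Assume from now on that $P$ is globally regular. Let $k$ be a large integer and
$0\le j\le d$. By the mean value property, the functional
$g\mapsto(\p_\zeta^jg_s)(-k)$ on $\A$ has the form $g\mapsto(g,\chi)$, with
$\chi\in C_0^\infty(\W)$ invariant. Let $v\in W^s$ satisfy
$\la g,v\ra=(g,\chi)$ for all $g\in W^s$. This is a coercive variational
problem with smooth coefficients, so $v\in C^\infty(\overline\W)$ by elliptic
boundary regularity \cite{Ag}. The inner product is invariant under the
rotations of $z_2$. Hence $Pv$ lies in $\A$. It represents the functional, and
it is smooth by assumption.

We have $d+1$ such functions, so a nontrivial combination satisfies any $d$
homogeneous linear conditions. Thus there are $c_k\in\C^{d+1}$ with $|c_k|=1$
and $f^k\in\A\cap C^\infty(\overline\W)$ such that
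\begin{equation}\label{rep}
\la g,f^k\ra=L_k(g):=\sum_{j=0}^dc_{kj}\,(\p_\zeta^jg_s)(-k),\qquad g\in\A,
\end{equation}
and such that the $z_1$-derivatives of $f^k$ of order less than $d$ vanish at
the boundary point $(0,1)$.

The $d$-th derivative of $f^k$ is bounded. Integrating it along the positive
$z_1$-axis and then along circular arcs, we get
$|f_j^k|\le C_ke^{(\lfloor a\rfloor+1)y}$ on $X$ for $0\le j\le s$. Hence
$$
M_k:=\max_l\,e^{-a(l+k)}\|f^k\|_{[l]}
$$
is finite and attained. Since $\beta>3/2$, the weight $\omega$ is bounded below
on the disc $|\zeta+k|\le3/2$, uniformly for large $k$. Cauchy's estimates and
\eqref{rep} then give
\begin{equation}\label{en}
\la f^k,f^k\ra\le C .
\end{equation}

\smallskip
\emph{Step 4. The sequence $M_k$ is bounded.}
Suppose that $M_k\to\infty$ along a subsequence, and let the maximum be
attained at $l=-\nu_k$. By \eqref{en}, $\nu_k\to+\infty$. The functions
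$h^k=f^k/\|f^k\|_{[-\nu_k]}$ satisfy \eqref{win} with $C=1$, with equality at
$l=0$. Moreover,
$$
|\la h^k,g\ra|=M_k^{-1}e^{a(\nu_k-k)}|L_k(g)| .
$$
It follows that $\la h^k,g^k\ra\to0$ whenever, for some fixed $c,C>0$,
\begin{equation}\label{test}
|g_0^k|\le Ce^{-c(\nu_k-k)^2}\quad\text{on the disc }|\zeta+k|\le1 .
\end{equation}

This applies to $g^{k,b}$. By \eqref{lim}, the bounded function $e^{-ay}H_s(y)$
annihilates all translates of $e^{ay}\kappa(y)$. By \eqref{lap} and the choice
of $a$, the Fourier transform of the latter function has no real zero.
Wiener's theorem gives $H_s=0$. Then $p(\p_\zeta)H_0=0$ and $H_0=O(e^{ay})$ as
$y\to-\infty$. So $H_0=0$, and all the $H_j$ vanish.

Next we show that, for $j<s$ and every $l$,
\begin{equation}\label{low}
\int_{|y-l|<1}|H_j^k|^2\omega_k\,dy\,d\theta\longrightarrow0 .
\end{equation}
Let $r_k=e^{l-\nu_k}$ and $0<\eta<1$. For $0\le\tau\le\eta$ the map
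$(z_1,z_2)\mapsto(z_1+\tau r_ke^{ix},z_2)$ preserves volume. For large $k$ it
sends $\W\cap\{|\log(r/r_k)|<1\}$ into $\W\cap\{|\log(r/r_k)|<2\}$. When
$\tau=\eta$ we have $\cos(\theta-x)\ge\eta/4$ on the image, so that
$\zeta+\nu_k$ stays there in a fixed compact subset of $\Sigma$, on which
$H_j^k\to0$ uniformly. Apply the fundamental theorem of calculus in $\tau$ to
$(h^k)^{(j)}$, and bound $(h^k)^{(j+1)}$ by \eqref{win}. This shows that the
upper limit in \eqref{low} is at most $C_l\eta^2$, and proves \eqref{low}.

Consequently a subsequence of the measures $|H_s^k|^2\omega_k\,dy\,d\theta$
converges to a measure $\mathfrak m$ carried by the two lines
$\theta=\pm\beta$. It has mass at least $1$ in $|y|\le1$, and mass at most
$e^{2al}$ in $|y-l|<1$. For $\eps>0$ let
$\Gamma(\zeta)=e^{-2a\zeta-\eps\zeta^2}$ and $g^k=\Gamma(\zeta+\nu_k)h^k$.
These functions belong to $\A$ and satisfy \eqref{test}. After translation,
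$g^k_s$ equals $\Gamma H_s^k$ plus a combination of products of derivatives of
$\Gamma$ with the $H_j^k$, $j<s$. By \eqref{ip}, \eqref{win} and \eqref{low} we
obtain $\int\overline\Gamma\,d\mathfrak m=0$. The real part of this identity is
$$
\int e^{-2ay-\eps y^2}\cos\bigl(2\beta(a+\eps y)\bigr)\,d\mathfrak m=0 .
$$
Since $\cos2a\beta\ne0$, there is $c>0$ such that, for $|y|\le c/\eps$, the
cosine has constant sign and absolute value at least $c$. The contribution of
this region stays away from $0$ as $\eps\to0$. The remaining contribution is
$O\bigl(\sum_{l>c/\eps-2}e^{-\eps l^2}\bigr)$, which tends to $0$. This is a
contradiction.

\smallskip
\emph{Step 5. Counting zeros.}
By Step 4 we may apply Step 2 with $h^k=f^k$ and $\nu_k=k$. We may also assume
that $c_k\to c$, with $|c|=1$. By \eqref{win} and \eqref{en}, the limit
satisfies $|H_s(y)|\le C\min(1,e^{ay})$. Thus
$\tilde H(\lambda)=\int H_s(y)e^{-\lambda y}\,dy$ is holomorphic for
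$0<\re\lambda<a$. From \eqref{lim} and \eqref{rep},
$$
2^s\int H_s(y)\kappa(y-b)\,dy=\sum_{j=0}^d\bar c_j\,\gamma^{(j)}(-b).
$$
Multiply by $e^{-\lambda b}$, integrate in $b$, use \eqref{lap}, and cancel
$\tilde\gamma$. We find that
$$
2^s\tilde H(\lambda)\Phi(\lambda)=\sum_{j=0}^d\bar c_j(-\lambda)^j,
\qquad0<\re\lambda<a .
$$
The right side is a nonzero polynomial of degree at most $d$, which
contradicts \eqref{zeros}.
\end{proof}

\begin{remark}\label{logw}
When $s=0$ the weight enters only through \eqref{om}, and $v=\chi/m$ has
compact support. We shall need the following variant. Let $\rho$ be an
invariant defining function of $\W$ with $\ell:=-\log(-\rho)\ge1$ on $\W$.
\emph{Then the Bergman projection of $L^2(\W,\ell^{-1}dV)$ is not globally
regular.}

To see this, take $s=0$ and $m=1/\ell$. Replace $f_0$ by
$(1-\zeta)^{-1/2}z_1f$ and $\omega$ by $|1-\zeta|\omega$, which preserves
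\eqref{ip}. Now $-\rho$ is comparable to $2r\cos(\theta-x)-r^2-\phi(x)$. Hence
$|1-\zeta|/\ell$ is bounded on $\W$, and it tends to $1$ as $r\to0$, uniformly
for $|x|\le\mu$ and $|\theta-x|\le\pi/2-\eta$. So \eqref{om} holds with
$m_0=1$, and the rest of the proof is unchanged.
\end{remark}

\section{Regularity of the $(\dbar,\sigma)$-Neumann problem}

We return to an arbitrary $\Omega$. We first define the inner product, then
state the theorem and the three propositions on which it rests.

As in \cite{FKP}, we work with the signed distance $\varrho$ to $b\Omega$,
negative in $\Omega$. The normal segments identify a collar
$\{-2\delta<\varrho\le0\}$ with $b\Omega\times(-2\delta,0]$. A
\emph{tangential operator of order $m$} is a family of pseudodifferential
operators on $b\Omega$, with symbols in $S^m=S^m_{1,0}$, that depends smoothly
on $\varrho$.

Let $e$ be exterior multiplication by the unit form $2\dbar\varrho$. Its
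coefficients do not depend on $\varrho$, and $e^2=0$, $ee^*+e^*e=I$. In the
collar, $\dbar-\frac12e\p_\varrho$ is a tangential differential operator of
order one. For a scalar tangential operator $E$, acting on the coefficients of
forms, put
$$
E^\sharp=e^*e\,E\,e^*e+e\,E\,e^* .
$$
Then $E^\sharp$ preserves degrees and commutes with $e$ and $e^*$. Also
$E^\sharp-E=e^*e[E,e^*e]+e[E,e^*]$ has order one less than $E$.

Fix $0<\eps\le1/4$. Let $\sigma\in C^\infty(\overline\Omega)$ be supported in
$\{\varrho>-\delta\}$, and suppose that
\begin{equation}\label{sig}
0\le\sigma<\eps,\qquad
-\sigma\text{ is strictly plurisubharmonic at the points of }b\Omega .
\end{equation}
For instance, $\sigma$ may equal $c(R^2-|z|^2)$ near $b\Omega$, with $R$ large
and $c>0$ small. For $h>0$ consider the symbol
$$
a=(1+h^2|\xi|^2)^{\sigma/2},\qquad\xi\in T^*b\Omega .
$$
Differentiation in the base variables costs only powers of $\log|\xi|$, so
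$a^{\pm1}\in S^\eps$. Choose real functions $\chi_i$ on $b\Omega$, supported in
charts, with $\sum\chi_i^2=1$. Set
$E_\pm=\sum\chi_i\operatorname{Op}(a^{\pm1})\chi_i$, where $\operatorname{Op}$
is the left quantization in the $i$-th chart.

By the semiclassical calculus \cite[Chapter 14]{Zw}, both
$E_+^\sharp E_-^\sharp$ and $E_-^\sharp E_+^\sharp$ differ from $I$ by
operators of order $2\eps-1$ whose norms on $L^2(b\Omega)$ are $O(h)$. Fix $h$
so small that these norms are less than $1/2$, and let $A=E_+^\sharp$. Then $A$
is invertible, and $A^{-1}$ is a tangential operator that equals $E_-^\sharp$
modulo order $3\eps-1$. We have $A=I$ for $\varrho\le-\delta$, and we extend
$A$ by the identity to the rest of $\Omega$. Thus $A$ is a bijection of
$C^\infty_{(0,q)}(\overline\Omega)$.

The \emph{Sobolev space of variable order} $W^\sigma_{(0,q)}(\Omega)$ is the
completion of the smooth forms for the inner product
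$$
\la f,g\ra_\sigma=(Af,Ag).
$$
Since $a\in S^\eps$ and $a^{-1}\in S^0_{1,1/2}$, we have
$W^\eps\subset W^\sigma\subset L^2$. The $(\dbar,\sigma)$-Neumann problem is
\eqref{neu} for this inner product.

\begin{thm}\label{reg}
Let $\Omega\subset\C^n$ be any smoothly bounded pseudoconvex domain, let
$\sigma$ satisfy \eqref{sig}, and let $1\le q\le n$. For each
$f\in W^\sigma_{(0,q)}(\Omega)$ the $(\dbar,\sigma)$-Neumann problem has
exactly one solution $N_\sigma f$. The operator $N_\sigma$ is compact, and
$$
\|AN_\sigma f\|_k\le C_k\|Af\|_k,\qquad k=0,1,2,\dots
$$
Moreover $N_\sigma$, the canonical solution operator $\dbar^*N_\sigma$, and the
orthogonal projection of $W^\sigma_{(0,q-1)}(\Omega)$ onto $\ker\dbar$ are all
globally regular.
\end{thm}

We transfer the problem to $L^2$ by the unitary map $A$. Let $\D$ be the $L^2$
closure of $A\dbar A^{-1}$, and put
$$
Q(u,v)=(\D u,\D v)+(\D^*u,\D^*v),\qquad Q(u)=Q(u,u).
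$$
Here $u$ and $v$ are $(0,q)$ forms in $\dom Q=\dom\D\cap\dom\D^*$, and $q\ge1$.
In a chart we write $\la\xi\ra=(1+\sum\xi_j^2)^{1/2}$.

\begin{prop}\label{conj}
On smooth forms $\D=\dbar+B$, where $B$ is a tangential operator that vanishes
for $\varrho\le-\delta$. In any chart and frame its symbol is
$-\log\la\xi\ra\,\dbar\sigma\wedge{}$ modulo $S^0$.
\end{prop}

\begin{prop}\label{comp}
The set $\{u\in\dom Q:Q(u)+\|u\|^2\le1\}$ is relatively compact in $L^2$.
\end{prop}

\begin{prop}\label{smooth}
Let $u\in\dom Q$ and $f\in W^k$, and suppose that $Q(u,v)=(f,v)$ for all
$v\in\dom Q$. Then $u\in W^k$ and $\|u\|_k\le C_k(\|f\|_k+\|u\|)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{conj}]
Changes of chart, and composition on the right with smooth matrices, involve
only $\xi$-derivatives of the symbol. Since
$a^{-1}\p_\xi^\alpha a\in S^{-|\alpha|}$, the symbol of $A$ in any chart and
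frame is $a(I+b)$ modulo $S^{\eps-2}$, with $b\in S^{-1}$.

Because $A$ commutes with $e$, the commutator $[A,\dbar]$ is tangential. By the
composition formula its symbol is $-\dbar a\wedge{}+ab'$ modulo $S^{\eps-1}$.
Here $b'\in S^0$, and $\dbar a$ is computed with $\xi$ held fixed. We have
$a^{-1}\dbar a=\log\la\xi\ra\,\dbar\sigma$ modulo $S^0$. The symbol of $A^{-1}$
is $a^{-1}$ modulo $S^{3\eps-1}$. Since $4\eps-1\le0$, the operator
$B=[A,\dbar]A^{-1}$ has the stated symbol.
\end{proof}

Before the next two proofs we record some commutation relations. In the collar,
$\D$ and its formal adjoint $\D^t$ have the form
\begin{equation}\label{form}
\D=\tfrac12e\p_\varrho+Y,\qquad\D^t=-\tfrac12e^*\p_\varrho+Y',
\end{equation}
with $Y,Y'$ tangential of order one. In particular,
\begin{equation}\label{normal}
\p_\varrho u=2e^*(\D-Y)u-2e(\D^t-Y')u .
\end{equation}
Let $\Lambda=\bigl((1-\Delta_{b\Omega})^{1/2}\bigr)^\sharp$. This operator is
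elliptic of order one, with scalar principal symbol. It is self-adjoint and at
least $I$ on $L^2(b\Omega)$, and it commutes with $e$, $e^*$ and $\p_\varrho$.
Put $J_\tau=(1+\tau\Lambda)^{-1}$ for $0<\tau\le1$, and
$\ad Y=\Lambda Y\Lambda^{-1}-Y$. The operators $\ad^iY$, $i\ge1$, have order
zero. Direct computation gives
$$
[J_\tau,Y]=-J_\tau(\ad Y)\,\tau\Lambda J_\tau,\qquad
(\Lambda J_\tau)Y(\Lambda J_\tau)^{-1}=Y+J_\tau\ad Y .
$$
The first identity shows that $[J_\tau,\D]$ and $[J_\tau,\D^t]$ are uniformly
bounded on $L^2$ and tend strongly to $0$ as $\tau\to0$. Iterating the second,
we find that $S=(\Lambda J_\tau)^k$ satisfies
\begin{equation}\label{comm}
S\D=(\D+Z)S,\qquad S\D^t=(\D^t+Z')S .
\end{equation}
Here $Z=\sum_{i=1}^k\binom kiJ_\tau^i\ad^iY$, and $Z'$ is the same expression
in $Y'$. Both are bounded on $L^2$ uniformly in $\tau$.

Let $T$ be multiplication by a smooth function, or one of $J_\tau$ and $S$
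acting on forms supported in the collar. Then $T$ and $T^*$ are bounded on
$L^2$, preserve smoothness, and have bounded commutators with $\D$. Hence both
preserve $\dom Q$. We fix a cutoff $\chi_0(\varrho)$, supported in the collar
and equal to $1$ on a neighborhood of $\{\varrho\ge-\delta\}$.

\begin{proof}[Proof of Proposition \ref{comp}]
We first check that the smooth forms with $e^*u=0$ on $b\Omega$ are dense in
$\dom Q$. Let $u\in\dom Q$. Then $(1-\chi_0)u\in W^1$, by interior ellipticity.
The forms $J_\tau\chi_0u$ tend to $\chi_0u$ in the graph norm. Their tangential
derivatives are in $L^2$, so they lie in $W^1$ by \eqref{normal}. By Green's
formula, a form $v\in W^1$ lies in $\dom\D^*$ exactly when $e^*v=0$ on
$b\Omega$. Such a form is a limit in $W^1$ of smooth forms with the same
boundary condition. This proves the density.

By a partition of unity we may now assume that $u$ is smooth, satisfies the
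boundary condition, and has small support. If the support lies in a fixed
compact subset of $\Omega$, then $\|u\|_1^2\le C(Q(u)+\|u\|^2)$, because $B$
has order less than one. Rellich's lemma settles this case.

Suppose then that $u$ is supported in a boundary chart $(x,\varrho)$ in which
$-\sigma$ is uniformly strictly plurisubharmonic. Use an orthonormal frame of
$(0,1)$ forms that is independent of $\varrho$ and contains $2\dbar\varrho$.
Then $e$ is a constant matrix. For $t\ge0$ put
$$
\D_t=e^{t\sigma}\,\dbar\,e^{-t\sigma}=\dbar-t\,\dbar\sigma\wedge{}.
$$
As $\Omega$ is pseudoconvex, the Morrey--Kohn--H\"ormander identity with weight
$e^{2t\sigma}$ (see \cite[Chapter 2]{St2}) gives
\begin{equation}\label{mkh}
c\,t\,\|v\|^2\le\|\D_tv\|^2+\|\D_t^*v\|^2
\end{equation}
for smooth $v$ supported in the chart with $e^*v=0$ on $b\Omega$. The constant
$c>0$ does not depend on $t$.

Choose a real $\psi\in C_0^\infty(-1,1)$ with
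$\sum_{j\in\mathbb Z}\psi(t-j)^2=1$. For $j\ge0$ let $\Psi_j$ be the Fourier
multiplier $\psi(\log\la\xi\ra-j)$ in the variable $x$, acting on the
coefficients in our frame. Let $\chi$ be a cutoff supported in the chart and
equal to $1$ near the support of $u$. The forms $u_j=\chi\Psi_ju$ satisfy the
boundary condition.

The sequences $\bigl(\psi(\log\la\xi\ra-j)\bigr)_j$ and
$\bigl((\log\la\xi\ra-j)\psi(\log\la\xi\ra-j)\bigr)_j$ are symbols of order
zero with values in $\ell^2$, and each $\Psi_j$ commutes with $e\p_\varrho$ and
$e^*\p_\varrho$. Proposition \ref{conj} and the symbol calculus therefore give
$$
\sum_j\|\D_ju_j-\chi\Psi_j\chi\D u\|^2
+\sum_j\|\D_j^*u_j-\chi\Psi_j\chi\D^*u\|^2\le C\|u\|^2 .
$$
By pseudolocality, $\sum_jj\|(1-\chi)\Psi_ju\|^2\le C\|u\|^2$. Apply
\eqref{mkh} with $t=j$ and $v=u_j$, and sum over $j$. With $\hat u$ the Fourier
transform in $x$, we obtain
\begin{equation}\label{loggain}
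\iint\log\la\xi\ra\,|\hat u(\xi,\varrho)|^2\,d\xi\,d\varrho
\le C\bigl(Q(u)+\|u\|^2\bigr).
\end{equation}
On the set in question, the part of $u$ with $|\xi|>R$ is thus uniformly small
in $L^2$ when $R$ is large. By \eqref{normal}, the part with $|\xi|\le R$ is
bounded in $W^1$. Rellich's lemma again gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
On $\{\varrho<-\delta\}$ the form $u$ solves $-\frac14\Delta u=f$. Interior
regularity gives the estimate for $(1-\chi_0)u$. It also shows that $\chi_0u$
satisfies the hypothesis of the proposition, with a right side whose $W^k$ norm
is at most $C(\|f\|_k+\|u\|)$. So we may assume that $u$ and $f$ are supported
in the collar.

Take $v=S^*Su$. The adjoint of the second relation in \eqref{comm} is
$\D S^*=S^*(\D+Z'^*)$. Therefore
$$
(\D u,\D S^*Su)=\bigl((\D+Z)Su,(\D+Z'^*)Su\bigr).
$$
The analogous identity holds for $\D^*$, with $Z$ and $Z'$ interchanged. Since
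$Q(u,S^*Su)=(Sf,Su)$, it follows that
$$
Q(Su)\le C\bigl(\|Sf\|^2+\|Su\|^2\bigr)\le C'\bigl(\|f\|_k^2+\|Su\|^2\bigr),
$$
uniformly in $\tau$.

The operator $\Lambda^{-k}$ is bounded and injective. By Proposition
\ref{comp} and Ehrling's lemma, for each $\eta>0$ we have
$$
\|v\|^2\le\eta\,Q(v)+C_\eta\|\Lambda^{-k}v\|^2
$$
for all $v\in\dom Q$ with support in that of $\chi_0$. Apply this to $v=Su$,
with $\eta$ small, and note that $\|\Lambda^{-k}Su\|\le C\|u\|$. We get
$$
Q(Su)+\|Su\|^2\le C\bigl(\|f\|_k^2+\|u\|^2\bigr).
$$
Let $\tau\to0$ and use \eqref{comm}. This bounds the $L^2$ norms of
$\Lambda^ku$, $\Lambda^k\D u$ and $\Lambda^k\D^*u$. By \eqref{normal} it also
bounds that of $\Lambda^{k-1}\p_\varrho u$.

Finally, by \eqref{form}, the equation $(\D\D^t+\D^t\D)u=f$ reads
$$
\p_\varrho^2u=-4f+Y_1\p_\varrho u+Y_2u ,
$$
with $Y_i$ tangential of order $i$. Differentiating it in $\varrho$, we bound
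$\Lambda^{k-j}\p_\varrho^ju$ successively for $j=2,\dots,k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
By Proposition \ref{comp}, the self-adjoint operator $\Box=\D\D^*+\D^*\D$ has
compact resolvent on $(0,q)$ forms. Suppose that $\Box u=0$. Then $\D u=0$ and
$\D^*u=0$, and $u$ is smooth by Proposition \ref{smooth}. Kohn's theorem
\cite{Ko1} gives a smooth $v$ with $\dbar v=A^{-1}u$. So $u=\D Av$, and
$\|u\|^2=(Av,\D^*u)=0$.

Hence $\Box$ has a compact inverse, and $N_\sigma=A^{-1}\Box^{-1}A$.
Proposition \ref{smooth} gives the estimates, and with them the global
regularity of $N_\sigma$. On smooth forms in its domain, $\dbar^*$ equals
$A^{-1}\D^tA$, which preserves smoothness. Thus $\dbar^*N_\sigma$ and the
projection $I-\dbar^*N_\sigma\dbar$ are globally regular as well.
\end{proof}

\section{Hyperplane sections and the classical Neumann operator}

In this section all adjoints are taken in $L^2$, and
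$Q(f)=\|\dbar f\|^2+\|\dbar^*f\|^2$. We write
$\Lv g(v)=\sum g_{z_j\bar z_k}v_j\bar v_k$ for the complex Hessian.

By \cite{DF1}, there are a smooth defining function $\rho$ of $\Omega$ and
$\eta\in(0,1)$ such that $-(-\rho)^\eta$ is strictly plurisubharmonic in
$\Omega$. The supremum of the possible exponents $\eta$ is the
\emph{Diederich--Forn\ae ss index}. We fix such $\rho$ and $\eta$, and put
$$
\ell=-\log(-\rho),\qquad\varphi=(1+|z|^2)\log\ell .
$$
After multiplying $\rho$ by a small positive constant, we may assume that
$\ell\ge\ell_0$ on $\Omega$. Here $\ell_0$ is a large constant, depending only
on $\eta$ and $R=\sup_\Omega|z|$.

\begin{thm}\label{lift}
For every smoothly bounded pseudoconvex domain $\Omega\subset\C^n$, the set
$$
\widetilde\Omega=\Bigl\{(z,w)\in\Omega\times\C:
\rho(z)+\exp\bigl(-|w|^{-2/(1+|z|^2)}\bigr)<0\Bigr\}
$$
is a smoothly bounded pseudoconvex domain. The hyperplane $w=0$ is transverse
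to its boundary and cuts out $\Omega$. The classical Neumann operator of
$\widetilde\Omega$ is compact on $(0,q)$ forms for all $q\ge1$.
\end{thm}

Compactness implies that these Neumann operators, and the Bergman projection of
$\widetilde\Omega$, are bounded on $W^k(\widetilde\Omega)$ for all $k\ge0$; see
\cite{KN} and \cite[Chapters 4 and 5]{St2}. We shall draw three consequences.
The first says that Kohn's weight gives global regularity if the constant $t$
is replaced by $\log\log(1/|\rho|)$.

\begin{cor}\label{weight}
On every smoothly bounded pseudoconvex domain $\Omega$, the Bergman projection
$P_\varphi$ of $L^2(\Omega,e^{-\varphi}dV)$ is globally regular. For each $k$
it is bounded in the norm
$\bigl(\sum_{|\alpha|\le k}\int|D^\alpha f|^2e^{-\varphi}\,dV\bigr)^{1/2}$.
\end{cor}

\begin{cor}\label{index}
For each $n\ge3$, the smoothly bounded pseudoconvex domains in $\C^n$ on which
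$N_0$ is compact in all positive degrees include
\begin{enumerate}
\item[(a)] domains of arbitrarily small Diederich--Forn\ae ss index;
\item[(b)] domains whose boundary contains a complex manifold of dimension
$n-2$.
\end{enumerate}
\end{cor}

For $n=3$, part (b) is due to Wang, Yuan and Zhang \cite{WYZ}. The dimension
$n-2$ cannot be raised, since a complex hypersurface in the boundary prevents
compactness on $(0,1)$ forms \cite{SS}.

\begin{cor}\label{jets}
There are two smoothly bounded pseudoconvex domains in $\C^3$ that have the
same set $K$ of weakly pseudoconvex boundary points, whose defining functions
agree to infinite order at every point of $K$, and which behave as follows. On
the first, $N_0$ is compact and globally regular. On the second, neither the
Bergman projection nor $N_0$ on $(0,1)$ forms is globally regular.
\end{cor}

We need a standard inequality, for a weight that is not smooth up to the
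boundary. The regularization in the proof is Straube's \cite{St1}.

\begin{lem}\label{psh}
Let $G$ be a bounded pseudoconvex domain. Let $\lambda\in C^\infty(G)$ satisfy
$0\le\lambda\le1$ and $\Lv\lambda(v)\ge\kappa|v|^2$, where $\kappa\ge0$ is
continuous on $G$. Then $\int_G\kappa|f|^2\,dV\le3\,Q(f)$ for all $(0,q)$ forms
$f\in\dom Q$ with $q\ge1$.
\end{lem}

\begin{proof}
If $G$ is smoothly bounded and $\lambda\in C^2(\overline G)$, this follows from
the twisted Morrey--Kohn--H\"ormander inequality, with constant $\exp(1)$; see
\cite[Section 2]{BS}. In general, exhaust $G$ by smoothly bounded pseudoconvex
domains $G_j\Subset G$. Let $g=\dbar^*f$, and let $P_j$ be the orthogonal
projection onto $\ker\dbar$ in $L^2_{(0,q-1)}(G_j)$. By the $L^2$ existence
theory there is a form $f_j$ on $G_j$ with
$$
\dbar f_j=\dbar f,\qquad\dbar^*f_j=g-P_jg,\qquad
\|f_j\|^2\le C\,Q(f_j)\le C\,Q(f).
$$
Extend all these forms by zero. A weak limit $g'$ of a subsequence of $P_jg$ is
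$\dbar$-closed on $G$, so $\|P_jg\|^2=(P_jg,g)\to(g',g)=0$ along that
subsequence. Thus $P_jg\to0$. Every weak limit of the $f_j$ therefore lies in
$\dom Q$ and has the same $\dbar$ and $\dbar^*$ as $f$, so it equals $f$. We
have $\int\kappa|f_j|^2\le3Q(f)$, and the lemma follows by weak lower
semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
The exponential term is smooth and vanishes to infinite order on $w=0$. Its
derivative in $|w|$ is positive for $w\ne0$. Hence $\widetilde\Omega$ is
smoothly bounded, and the assertion about the hyperplane holds. Solving the
defining inequality for $|w|$, we find that
$$
\widetilde\Omega=\{(z,w)\in\Omega\times\C:\lambda<1\},\qquad
\lambda=|w|^2e^{\varphi(z)} .
$$

The plurisubharmonicity of $-e^{-\eta\ell}$ means that
$\Lv\ell(v)\ge\eta|\p\ell(v)|^2$. If $\ell_0\ge2/\eta$, it follows that
\begin{equation}\label{logl}
\Lv(\log\ell)(v)\ge\frac{\Lv\ell(v)}{2\ell}
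\ge\frac{\eta}{2\ell}|\p\ell(v)|^2 .
\end{equation}
Therefore, if $\ell_0$ is large enough,
\begin{align*}
\Lv\varphi(v)
&\ge\log\ell\,|v|^2+\frac{\eta}{2\ell}|\p\ell(v)|^2
-\frac{2R}{\ell}|v|\,|\p\ell(v)|\\
&\ge\frac12\log\ell\,|v|^2+\frac{\eta}{4\ell}|\p\ell(v)|^2 .
\end{align*}
In particular $|\p\varphi(v)|^2\le C\log\ell\;\Lv\varphi(v)$.

For $(v,b)\in\C^n\times\C$ we have
\begin{equation}\label{hess}
\Lv\lambda(v,b)=\lambda\,\Lv\varphi(v)+e^\varphi|b+w\,\p\varphi(v)|^2 .
\end{equation}
Thus $b\widetilde\Omega$ is strictly pseudoconvex outside
$K=b\Omega\times\{0\}$, and it is pseudoconvex everywhere by continuity. On
$\widetilde\Omega$ we have $|w|^2\le e^{-\varphi}\le1/\ell$, whence
$$
\lambda\log\ell\,|b|^2\le2e^\varphi|b+w\,\p\varphi(v)|^2
+C\,\frac{(\log\ell)^2}{\ell}\,\lambda\,\Lv\varphi(v).
$$
Together with \eqref{hess} this gives
$\Lv\lambda(v,b)\ge c\,\lambda\log\ell\,(|v|^2+|b|^2)$. By Lemma \ref{psh},
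\begin{equation}\label{outer}
\int_{\widetilde\Omega}\lambda\log\ell\,|f|^2\,dV\le C\,Q(f).
\end{equation}

We now remove the factor $\lambda$. For a function $g$ on the disc $|w|<r$,
\begin{equation}\label{disc}
\int|g|^2\le C\int\frac{|w|^2}{r^2}|g|^2
+Cr^2\int\Bigl|\frac{\p g}{\p\bar w}\Bigr|^2 ,
\end{equation}
with an absolute constant. Indeed, let $\chi$ be a cutoff supported in the disc
and equal to $1$ for $|w|\le r/2$, with $|\nabla\chi|\le C/r$. Poincar\'e's
inequality and an integration by parts give
$\|\chi g\|\le Cr\|\p(\chi g)/\p\bar w\|$, and \eqref{disc} follows.

Let $f\in\dom Q$ be smooth up to the boundary. Apply \eqref{disc} to its
coefficients on each fiber, where $r^2=e^{-\varphi(z)}\le1/\ell$. Multiply by
$\log\ell$ and integrate in $z$. The Morrey--Kohn identity gives
$\|\p f/\p\bar w\|^2\le Q(f)$. With \eqref{outer} we obtain
\begin{equation}\label{full}
\int_{\widetilde\Omega}\log\ell(z)\,|f|^2\,dV\le C\,Q(f).
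\end{equation}
By density this holds on all of $\dom Q$.

Since $\ell\to\infty$ at $K$, the forms with $Q(f)\le1$ have uniformly small
$L^2$ mass near $K$. Outside any neighborhood of $K$ they are bounded in
$W^{1/2}$, by the subelliptic estimate at strictly pseudoconvex points (see
\cite[Chapter 3]{St2}). So they form a relatively compact subset of $L^2$,
which is equivalent to the compactness of the Neumann operator.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weight}]
We use the device of Forelli and Rudin \cite{FR}. Regard a function $f$ on
$\Omega$ as a function on $\widetilde\Omega$ that is independent of $w$. The
fibers have area $\pi e^{-\varphi}$, and the Bergman projection $\widetilde P$
of $\widetilde\Omega$ commutes with the rotations of $w$. Hence
$\widetilde Pf=P_\varphi f$. The norms in the statement are equivalent to those
of $W^k(\widetilde\Omega)$, which gives the estimates. If $f$ is smooth on
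$\overline\Omega$, then $\widetilde Pf$ is smooth on the closure of
$\widetilde\Omega$, and we restrict it to $w=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
Every defining function of $\widetilde\Omega$ restricts to a defining function
of $\Omega$. So the index of $\widetilde\Omega$ is at most that of $\Omega$.
The index of $\W$ tends to $0$ as $\mu\to\infty$ \cite{DF2}. For (a), apply
Theorem \ref{lift} $n-2$ times, starting from $\W$. For (b), apply it once to a
smoothly bounded convex domain in $\C^{n-1}$ whose boundary contains an open
piece of a real hyperplane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jets}]
Take $\Omega=\W$. We may choose $\rho$ invariant: write $\rho=g\rho_0$ with
$\rho_0$ an invariant defining function, and replace $g^\eta$ by its average
over the rotations of $z_2$. The first domain is $\widetilde\W$. The second is
$$
\W'=\{\rho(z)+\exp(-|w|^{-2})<0\}=\{(z,w)\in\W\times\C:|w|^2\ell(z)<1\}.
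$$
The two defining functions agree to infinite order on $K=b\W\times\{0\}$, and
at the points of $K$ the Levi form vanishes in the $w$ direction. By
\eqref{logl}, $\log\ell$ is strictly plurisubharmonic. Formula \eqref{hess},
with $\log\ell$ in place of $\varphi$, then shows that $b\W'$ is strictly
pseudoconvex outside $K$.

On functions independent of $w$, the Bergman projection of $\W'$ is that of
$L^2(\W,\ell^{-1}dV)$. By Remark \ref{logw} it is not globally regular. Since
it equals $I-\dbar^*N_0\dbar$, neither is $N_0$.
\end{proof}

{\bf Final Remarks.}
Corollary \ref{jets} shows that, in $\C^3$, no condition expressed through the
set of weakly pseudoconvex points and the derivatives of a defining function on
that set can be equivalent to global regularity. The construction needs an
extra variable, and it says nothing about such characterizations in $\C^2$.

The proof of Theorem \ref{irr} uses the invariance of the inner product under
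the rotations of $z_2$. We have not treated inner products with arbitrary
smooth coefficients. In Theorem \ref{reg} the order is measured in the
tangential directions and is close to zero. We have not studied the products
$\la Af,Ag\ra_s$ with $s\ge1$.

\end{document}
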